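\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\cP{\mathcal{P}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cI{\mathcal{I}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\bX{\mathbf{X}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Multi-dimensional Hales--Jewett in the primes]{A multi-dimensional density Hales--Jewett theorem for the primes via an extension principle}
\author{Claude}
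\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cP$ be the set of primes. We show that every dense subset of $\cP^d$, written in any fixed base, contains a combinatorial line. For primes with $n$ digits, the line may be chosen to have boundedly many wildcards, or to have all its wildcards among the last $O((\log n/\log\log n)^2)$ digits. We determine the trade-off between these two requirements up to constant factors. We also prove the IP Szemer\'edi theorem in $\cP^d$ for arbitrary IP systems with polylogarithmically many generators. Each result strengthens the multi-dimensional Szemer\'edi theorem in the primes. The main tool is an extension principle, which converts a compatible family of probability measures on sets of words of bounded complexity into a random set of words with the same line statistics.
\end{abstract}

\maketitle

\section{Introduction}

Szemer\'edi's theorem \cite{sz} and its multi-dimensional form \cite{fk78} both have analogues in the primes $\cP$. The first analogue is the Green--Tao theorem \cite{gt}. The second was proved by Tao and Ziegler \cite{tz} and by Cook, Magyar and Titichetrakun \cite{cmt}, and a shorter proof was then found by Fox and Zhao \cite{fz}. Write $[N]:=\{1,\ldots,N\}$, and say that $A\subset(\cP\cap[N])^d$ is \emph{$\delta$-dense} if $|A|\geq\delta|\cP\cap[N]|^d$.

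\begin{theorem}[Multi-dimensional Szemer\'edi theorem in the primes]\label{old}
Let $d\geq1$, $v_1,\ldots,v_k\in\Z^d$ and $\delta>0$. For large $N$, any $\delta$-dense $A\subset(\cP\cap[N])^d$ contains a constellation $a+rv_1,\ldots,a+rv_k$ with $a\in\Z^d$ and $r$ a positive integer.
\end{theorem}

For dense subsets of $\Z^d$, Furstenberg and Katznelson went on to prove two stronger results. Their IP Szemer\'edi theorem \cite{fk85} allows one to take $r$ to be a subset sum of any prescribed long list of integers. This in turn follows from their density Hales--Jewett theorem. To state it, let $\Sigma$ be a finite alphabet. A \emph{variable word} $\ell$ is a word over $\Sigma\cup\{*\}$ in which $*$ occurs, and the places where it occurs form the \emph{wildcard set}. Replacing every $*$ by $j\in\Sigma$ gives a word $\ell(j)$, and $\{\ell(j):j\in\Sigma\}$ is a \emph{combinatorial line}.

\begin{theorem}[Density Hales--Jewett theorem {\cite{fk91}, \cite{polymath}}]\label{dhj}
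Let $\delta>0$. If $n$ is large in terms of $|\Sigma|$ and $\delta$, then any subset of $\Sigma^n$ with at least $\delta|\Sigma|^n$ elements contains a combinatorial line.
\end{theorem}

In this paper we carry both results over to $\cP^d$. Fix a base $b\geq2$ and let $\Sigma:=\{0,\ldots,b-1\}^d$. By expanding all coordinates in base $b$, we regard a point of $\{0,\ldots,b^n-1\}^d$ as a word over $\Sigma$ with places $0,\ldots,n-1$. A combinatorial line with wildcard set $\alpha$ is then a grid
$$\{a+rv:v\in\Sigma\},\qquad r=\sum_{u\in\alpha}b^u,$$
in which every coordinate of $a$ has the digit $0$ at every place of $\alpha$.

\begin{theorem}[Multi-dimensional density Hales--Jewett theorem in the primes]\label{main}
Let $d\geq1$, $b\geq2$ and $\delta>0$. There is a constant $K=K(d,b,\delta)$ with the following property. Suppose that $n\geq K$ and
$$K\Big(\frac{\log n}{\log\log n}\Big)^2\leq m\leq n.$$
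Then every $\delta$-dense $A\subset(\cP\cap[b^n])^d$ contains a combinatorial line whose wildcard set $\alpha$ satisfies
$$\alpha\subset\{0,\ldots,m-1\},\qquad|\alpha|\leq K\frac{\log n}{\log m}.$$
\end{theorem}

Theorem \ref{old} follows by translating the shape into $\{0,\ldots,b-1\}^d$ and choosing $n$ with $b^{n-1}<N\leq b^n$. If we take $b$ to be a power of two and $m=n$, we find that the dilation $r$ in Theorem \ref{old} can be required to be a sum of \emph{boundedly many} powers of two. Both bounds in Theorem \ref{main} are best possible, apart from the value of $K$.

\begin{proposition}[Sharpness]\label{sharp}
Let $d\geq1$, $b\geq2$ and $0<\delta<1$. There is $c>0$ such that the following hold for all large $n$ and all $2\leq m\leq n$.
\begin{itemize}
\item[(i)] Some $\delta$-dense subset of $(\cP\cap[b^n])^d$ contains no line with $\alpha\subset\{0,\ldots,m-1\}$ and $|\alpha|\leq\frac12\log n/\log m$.
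\item[(ii)] If $m\leq c(\log n/\log\log n)^2$, then some $\delta$-dense subset contains no line at all with $\alpha\subset\{0,\ldots,m-1\}$.
\end{itemize}
\end{proposition}

Our second theorem allows arbitrary generators in place of the powers of $b$. Here and below, $|h|$ is the supremum norm of a vector $h$.

\begin{theorem}[IP Szemer\'edi theorem in the primes]\label{ip}
Let $d,k\geq1$ and $\delta>0$. There is a constant $L=L(d,k,\delta)$ with the following property. Let $N\geq L$ and $m\geq\log^LN$, and let $h_{u,j}\in\Z^d$, for $u\in[m]$ and $j\in[k]$, satisfy $\sum_u|h_{u,j}|\leq N$ for each $j$. Then for every $\delta$-dense $A\subset(\cP\cap[N])^d$ there are $a\in\Z^d$ and a non-empty $\alpha\subset[m]$ such that
$$a+\sum_{u\in\alpha}h_{u,j}\in A\qquad\text{for all }j\in[k].$$
\end{theorem}

With $h_{u,j}=r_uv_j$, this places the dilation in Theorem \ref{old} among the subset sums of prescribed integers $r_1,\ldots,r_m$. Unlike in the dense case, the number of generators has to grow as a power of $\log N$; see Section \ref{remarks}.

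Among earlier refinements of Theorem \ref{old}, the closest to ours concern the size of $r$, a question raised in \cite[\S4]{tz}. This is the case $r_1=\cdots=r_m=1$. For $d=1$, polylogarithmic $r$ was obtained by Tao and Ziegler \cite{narrow}, and the exponent has most recently been improved by Shao \cite{shao}. Lott, Magyar, Petridis and Pintz \cite{lmpp} treat polynomial configurations in $\cP^d$ under a general position hypothesis, which excludes corners and grids. The exponents in \cite{shao} and \cite{lmpp} do not depend on $\delta$, whereas ours does. Digital restrictions on prime patterns in one dimension are studied by Han, Rahimi and Yang \cite{hry}, who restrict the digits of the difference, and in \cite{rd}, where the digits of the primes are restricted. The latter paper uses conditional copies of digit configurations, as we do.

The known proofs of Theorem \ref{old} do not appear to give our results. Those in \cite{tz} and \cite{fz} apply the dense theorem inside a large random grid consisting entirely of prime points, and they obtain such grids from the asymptotics for linear equations in primes. No such asymptotics are available when, as here, there are only polylogarithmically many dilations. A sieve majorant can handle a grid of any given size. However, the density of the primes in the majorant falls as the grid grows, while the size of the grid must be chosen in terms of that density. For $d=1$ one would break this circle with a dense model theorem. For $d\geq2$ that route meets the obstruction discussed in \cite{tz}: three vertices of an axis-parallel rectangle lie in $\cP^2$ only if the fourth does. The proof in \cite{cmt} overcomes this obstruction, but it rests on hypergraph removal, from which we do not know how to deduce Theorem \ref{dhj}.

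We keep from \cite{tz} the idea of attaching to each finite configuration a weighted probability measure, and of proving by the Cauchy--Schwarz inequality that these measures are compatible. We do so only for configurations of bounded \emph{complexity}. These may have arbitrarily many points, yet one sieve of fixed level handles all of them. The new step, carried out in Section \ref{extension}, shows that such partial data already suffice. The arithmetic input is then only standard sieve theory and the prime number theorem.

\section{The extension principle}\label{extension}

Throughout this section, $\Sigma$ is an alphabet with $k\geq2$ letters and $\sim_1,\ldots,\sim_d$ are equivalence relations on $\Sigma$. They are extended to words letter by letter. In the applications, $w\sim_iw'$ will mean that the points indexed by $w$ and $w'$ have the same $i^{\text{th}}$ coordinate.

\begin{definition}[Local laws]
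A set $F\subset\Sigma^D$ has \emph{$i$-complexity at most $s$} if for every $w\in F$ there is a set $C$ of at most $s$ positions such that each $w'\in F$ with $w'_c\sim_iw_c$ for all $c\in C$ satisfies $w'\sim_iw$. For $I\subset[d]$, we call $F$ \emph{$(I,s)$-admissible} if this holds for all $i\in I$. Subsets of admissible sets are admissible.

An \emph{$(I,s)$-local law} on $\Sigma^D$ assigns a probability measure $\mu_F$ on $\{0,1\}^F$ to each $(I,s)$-admissible $F$, in such a way that $\mu_{F'}$ is the marginal of $\mu_F$ whenever $F'\subset F$. We write $(X(w))_{w\in F}$ for random variables with law $\mu_F$.
\end{definition}

This complexity is a version of the teaching dimension of \cite{gk}, and it plays the role of the Cauchy--Schwarz complexity of \cite{linear}. Lines have complexity at most one. Note that an $(\emptyset,s)$-local law is simply a random subset of $\Sigma^D$.

\begin{theorem}[Density Hales--Jewett theorem for local laws]\label{local}
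Let $s:=2k^2(d+1)+1$ and $\delta>0$, and let $D$ be large in terms of $k,d,\delta$. Suppose that a $([d],s)$-local law on $\Sigma^D$ has $\PP(X(w)=1)\geq\delta$ for every $w$. Then there is a line on which $X$ is identically $1$ with positive probability.
\end{theorem}

The essential feature is that $s$ does not depend on $\delta$.

As in \cite{fk91} and \cite{austin}, we shall pass to a stationary object. Consider a word of length $D'$ over $\Sigma\cup\{*_1,\ldots,*_D\}$ in which all the $*_c$ occur, with their first occurrences in increasing order. It defines an injection $\phi:\Sigma^D\to\Sigma^{D'}$, which we call a \emph{substitution}. Substitutions are closed under composition, and $F$ and $\phi(F)$ have the same complexities. A \emph{stationary} local law consists of local laws on all the $\Sigma^D$, $D\geq0$, such that $\mu_{\phi(F)}=\mu_F$ for every admissible $F$ and every substitution $\phi$. In particular, every line then has the law $\mu_\Sigma$ of the line $\Sigma=\Sigma^1$.

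\begin{proposition}[Extension principle]\label{extend}
Let $i\in I$ and $s\geq4k^2+1$. For every stationary $(I,s)$-local law $\mu$ there is a stationary $(I\setminus\{i\},s-2k^2)$-local law $\mu'$ with $\mu'_\Sigma=\mu_\Sigma$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{local} assuming Proposition \ref{extend}]
Suppose that there are counterexamples for arbitrarily large $D$. The pullback of a counterexample under a substitution is again a counterexample. We use the Graham--Rothschild theorem \cite{gr}: if $D\leq M$, and $M'$ is large in terms of $k$, $M$ and the number of colours, then for any colouring of the substitutions $\Sigma^D\to\Sigma^{M'}$ there is a substitution $\psi:\Sigma^M\to\Sigma^{M'}$ such that all $\psi\circ\phi$, with $\phi:\Sigma^D\to\Sigma^M$, have the same colour.

We colour a substitution by a finite approximation to the pulled-back local law, and apply this theorem for $D=0,\ldots,M$ in turn. For each $M$ we obtain a counterexample on $\Sigma^M$ in which, for each $D\leq M$ and each admissible $F\subset\Sigma^D$, the measures $\mu_{\phi(F)}$ with $\phi:\Sigma^D\to\Sigma^M$ lie within $1/M$ of one another. Along a subsequence of $M$ they converge for every $F$. The limits form a stationary $([d],s)$-local law in which $\PP(X(w)=1)\geq\delta$ and $\mu_\Sigma(\{(1,\ldots,1)\})=0$.

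After $d$ applications of Proposition \ref{extend} we have a stationary law with the same two properties and with $I=\emptyset$. For each $D$, it gives a random subset of $\Sigma^D$ which has expected density at least $\delta$ and almost surely contains no line. This contradicts Theorem \ref{dhj}.
\end{proof}

To prove Proposition \ref{extend} we need some facts about box norms. If $\Phi$ is a real function of independent variables $t=(t_e)_{e\in\cE}$, with $\cE$ finite and non-empty, put
$$\|\Phi\|_\Box^{2^{|\cE|}}:=\E_{t^0,t^1}\prod_{\epsilon\in\{0,1\}^\cE}\Phi(t^\epsilon),\qquad t^\epsilon:=(t_e^{\epsilon_e})_{e\in\cE}.$$
If $\Psi_e$ does not depend on $t_e$, the Gowers--Cauchy--Schwarz inequality \cite[Appendix B]{linear} and H\"older's inequality give
\begin{equation}\label{gcs}
\Big|\E_t\,\Phi\prod_{e\in\cE}\Psi_e\Big|\leq\|\Phi\|_\Box\prod_{e\in\cE}\|\Psi_e\|_{L^{2^{|\cE|}}}.
\end{equation}
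Call a uniformly bounded array of random variables $g_t$ \emph{null} if $\E\prod_\epsilon g_{t^\epsilon}=0$ whenever $t^0_e\neq t^1_e$ for all $e$. Suppose that $g$ is null, that $t$ ranges over a grid of side $T$, and that the $\Psi_e(t)$ are bounded random variables with $\Psi_e(t)$ not depending on the index $t_e$. Only a proportion $O(1/T)$ of the boxes in the grid are degenerate, so \eqref{gcs} yields
\begin{equation}\label{null}
\E\,\E_t\,g_t\prod_{e\in\cE}\Psi_e(t)=o_{T\to\infty}(1).
\end{equation}

An array $(Y_t)_{t\in\Q^\cE}$ is \emph{exchangeable} if its finite-dimensional distributions are unchanged when an arbitrary injection $\Q\to\Q$ is applied to each coordinate separately. By Ryll-Nardzewski's theorem that contractable sequences are exchangeable \cite[Theorem 1.1]{kal}, it is enough to check this for increasing injections. The next lemma belongs to the Aldous--Hoover theory of such arrays (see \cite{kal}); we include a proof.

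\begin{lemma}\label{array}
Let $(Y_t)$ be an exchangeable array with values in a finite set, let $f$ be a real function on that set, and write $f_t:=f(Y_t)$. For infinite sets $S_e\subset\Q\setminus\{t_e\}$, put
$$\bar f_t:=\E\Big(f_t\ \Big|\ f_u:\ u\in\prod_e(S_e\cup\{t_e\}),\ u\neq t\Big).$$
Then
\begin{itemize}
\item[(a)] $\bar f_t$ does not depend on the sets $S_e$;
\item[(b)] the array $g_t:=f_t-\bar f_t$ is null;
\item[(c)] $\bar f_t=\E(f_t\mid Y_u:u\neq t)$.
\end{itemize}
\end{lemma}

\begin{proof}
By exchangeability, the $L^2$ norm of $\bar f_t$ is the same for all choices of the $S_e$. Each choice gives an orthogonal projection of the variable obtained from the largest choice, so (a) follows. In particular, the array of pairs $(Y_t,g_t)$ is exchangeable.

If $u_e\neq t_e$, we may compute $\bar f_u$ using a set $S_e$ which omits $t_e$. So for $u\neq t$, the variable $g_u$ is a function of $(f_{u'})_{u'\neq t}$. Since $g_t$ is orthogonal to all bounded functions of these variables, (b) follows.

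For (c) it suffices to show that $\E g_t\prod_e\Psi_e=0$ when each $\Psi_e$ is a function of finitely many $Y_u$ with $u_e\neq t_e$. Take a grid of side $T$ none of whose coordinates occurs in any of these $u$. For $t'$ in the grid, form $\Psi_e(t')$ from $\Psi_e$ by replacing each coordinate value $t_{e'}$ by $t'_{e'}$. Then $\Psi_e(t')$ does not depend on $t'_e$, and $\E g_{t'}\prod_e\Psi_e(t')=\E g_t\prod_e\Psi_e$. Now apply \eqref{null}.
\end{proof}

We now begin the proof of Proposition \ref{extend}. If $\sim_i$ has only one class then every set has $i$-complexity zero, and there is nothing to do. Otherwise, order $\Sigma$, and give the set
$$\cE:=\{(l,j)\in\Sigma^2:l\not\sim_ij\}$$
the lexicographic order. For $t\in[T]^\cE$, let $\sigma(t)$ be the concatenation, over $e=(l,j)\in\cE$ in this order, of the blocks
$$j^{\,t_e}\,l^{\,T+1-t_e},$$
where exponents denote repetition. We make two observations.
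\begin{itemize}
\item[(O1)] Write an admissible family of words as the rows of a matrix. By stationarity, the joint law of $X$ on the rows is unchanged if we delete a constant column, or a column equal to an earlier one. So this law depends only on the list of distinct non-constant columns, in order of first appearance.
\item[(O2)] Among blocks of a given length with at most two runs, the $\sim_{i'}$-class of a block is determined by two positions, for any $i'$. If the block changes class, use the positions on either side of the change. If it does not, use the first and last positions. Hence appending at most $k^2$ such blocks to the words of a set raises each complexity by at most $2k^2$.
\end{itemize}
By (O1), the joint law of an admissible family of variables $X(w,t):=X(w\sigma(t))$ depends on the indices $t$ only through their relative order in each coordinate. We may therefore allow $t\in\Q^\cE$. By Kolmogorov's theorem, a countable family of the $X(w,t)$ has a joint law as soon as its finite subfamilies are admissible.

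Let $F\subset\Sigma^D$ be $(I\setminus\{i\},s-2k^2)$-admissible, and let $F_1,\ldots,F_q$ be its $\sim_i$-classes. Each $F_a$ has $i$-complexity zero. So by (O2) the array
$$Y^a_t:=(X(w,t))_{w\in F_a},\qquad t\in\Q^\cE,$$
has a joint law, which is exchangeable. The $q$ arrays need not have a joint law with one another, but suitable parts of them do. Choose disjoint infinite sets $S_1,\ldots,S_q\subset\Q\setminus\{0\}$, and put
$$Z_a:=\big(Y^a_t:\ t\in(S_a\cup\{0\})^\cE,\ t\neq0\big).$$
Consider the words $w\sigma(t)$ occurring in $Z_1,\ldots,Z_q$. For $i'\in I\setminus\{i\}$, their $i'$-complexity is at most $s$ by (O2). Their $i$-complexity is at most $2k^2$, because the $\sim_i$-class of $\sigma(t)$ determines $t$, and $t$ determines $a$. Thus $(Z_1,\ldots,Z_q)$ has a joint law. Let $\pi_a(Z_a)$ be the conditional law of $Y^a_0$ given $Z_a$, and define
\begin{equation}\label{glue}
\mu'_F:=\E\big(\pi_1(Z_1)\otimes\cdots\otimes\pi_q(Z_q)\big).
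\end{equation}

By Lemma \ref{array}(a) and (c), for any function $f$ on $\{0,1\}^{F_a}$ we have
\begin{equation}\label{kernel}
\int f\,d\pi_a(Z_a)=\bar f_0.
\end{equation}
So \eqref{glue} is unchanged when the $S_a$ are shrunk or enlarged, provided that they stay infinite and disjoint. Any two choices $(S_a)$ and $(S'_a)$ can be shrunk until all $2q$ sets are disjoint, and both can then be enlarged to $(S_a\cup S'_a)$. Hence $\mu'_F$ is well defined. If $F'\subset F$ and $f$ depends only on the coordinates in $F'\cap F_a$, then $\bar f_0$ is the same whether it is computed from $F$ or from $F'$. So the $\mu'_F$ are compatible. They are also stationary, since a substitution $\phi$ carries classes to classes, and $w\sigma\mapsto\phi(w)\sigma$ is again a substitution.

It remains to show that $\mu'_\Sigma=\mu_\Sigma$. Write $\bX(w):=(X(w,t))_{t\in\Q^\cE}$. Since $s\geq4k^2+1$, the $\bX(w)$ have a joint law whenever $w$ ranges over a set whose complexities are at most $2k^2+1$, and these laws again obey (O1). In particular, $(\bX(j))_{j\in\Sigma}$ has a joint law. For $F=\Sigma$ and functions $f^a$ on $\{0,1\}^{F_a}$, we get from \eqref{kernel} that
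$$\int\prod_af^a\,d\mu_\Sigma=\E\prod_af^a_0,\qquad\int\prod_af^a\,d\mu'_\Sigma=\E\prod_a\bar f^a_0.$$
Changing one factor at a time, we are reduced to the following lemma.

\begin{lemma}[Counting lemma]
Let $V\subset\Sigma$ be a $\sim_i$-class and let $U:=\Sigma\setminus V$. Let $f$ be a function on $\{0,1\}^V$, put $f_t:=f((X(j,t))_{j\in V})$, and let $g:=f_0-\bar f_0$. Then for all bounded measurable functions $\Psi_l$,
$$\E\,g\prod_{l\in U}\Psi_l(\bX(l))=0.$$
\end{lemma}

\begin{proof}
Write $g=G((\bX(j))_{j\in V})$ with $G$ bounded and measurable. For a variable word $\ell$, put $g(\ell):=G((\bX(\ell(j)))_{j\in V})$. In each of the three steps below, the variable words consist of $*$ followed by at most $k^2$ blocks with at most two runs each. By (O2), all the variables in any one step have a joint law.

\emph{Step 1: the array $t\mapsto g(*\sigma(t))$ is null.} Consider the double array
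$$f_{t,t'}:=f\big((X(j\sigma(t)\sigma(t')))_{j\in V}\big),\qquad t,t'\in\Q^\cE,$$
and identify $\cE$ with $[|\cE|]$ as an ordered set. For $0\leq p\leq|\cE|$, take the subarray in which the $t_e$ with $e\leq p$ and the $t'_e$ with $e>p$ vary, and all other indices are zero. By (O1) it has the same law as $(f_t)$. Let $\bar f^{(p)}$ be the conditional expectation of $f_{0,0}$ that Lemma \ref{array} associates with it.

We claim that $\bar f^{(p)}=\bar f^{(p-1)}$ for $p\geq1$. Take the subarray in which the $t_e$ with $e<p$ and the $t'_e$ with $e>p$ vary, in which
$$(t_p,t'_p)=(\min(\tau,0),\max(\tau,0)),\qquad\tau\in\Q,$$
and in which all other indices are zero. The non-constant columns in the two blocks with index $p$ record whether $\tau$ exceeds various thresholds. These thresholds appear in increasing order, and all columns between the two blocks are constant. So this subarray also has the law of $(f_t)$. By Lemma \ref{array}(a), we get the same conditional expectation whether we sample negative or positive values of $\tau$. This is the claim.

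Consequently $g(*\sigma(0))=f_{0,0}-\bar f^{(0)}=f_{0,0}-\bar f^{(|\cE|)}$. The same argument applies with $(t,0)$ as the origin. Thus $g(*\sigma(t))$ is the array that Lemma \ref{array}(b) associates with $(f_{t,0})_t$, and so it is null.

\emph{Step 2: passing to wildcards.} Let $t\in[T]^\cE$ and $U'\subset U$. Form $\ell_{U',t}$ from $*\sigma(t)$ by making the replacement
$$j^{\,t_e}\,l^{\,T+1-t_e}\quad\longrightarrow\quad j^{\,t_e}\,{*}^{\,T+1-t_e}$$
in every block $e=(l,j)$ with $l\in U'$ and $j\in V$. Fix $t$, and consider the matrix with rows $\ell_{U',t}(j)$, indexed by $U'\subset U$ and $j\in V$. Apart from constant and repeated columns, it consists of the column $(U',j)\mapsto j$ followed by the columns
\begin{equation}\label{columns}
(U',j)\mapsto\begin{cases}j&\text{if }l\in U',\\ l&\text{if }l\notin U',\end{cases}
\end{equation}
for $l\in U$ in increasing order. Hence
$$\Theta:=\E\prod_{U'\subset U}g(\ell_{U',t})$$
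depends on neither $t$ nor $T$. We show that $\Theta=0$.

Given $\eps>0$, approximate $G$ to within $\eps$ in $L^1$ by a function $G'$ of finitely many coordinates, with $\|G'\|_\infty\leq\|G\|_\infty$. The law of $(\bX(\ell(j)))_{j\in V}$ is the same for all $\ell$. So replacing $G$ by $G'$ in the factors with $U'\neq\emptyset$ changes $\Theta$ by $O(\eps)$. Now $G'$ is a finite sum of products of functions of the individual $\bX(j)$. Moreover, if $l\in U'$ and $j\in V$, then the word $\ell_{U',t}(j)$ does not depend on $t_{(l,j)}$. After averaging over $t$, we are therefore left with finitely many expressions of the form \eqref{null}, with $g_t=g(*\sigma(t))$. Letting $T\to\infty$ and using Step 1, we get $\Theta=O(\eps)$. Hence $\Theta=0$.

\emph{Step 3: conclusion.} For $t\in[T]^U$, let $\ell_t$ consist of $*$ followed by the blocks ${*}^{\,t_l}\,l^{\,T+1-t_l}$, for $l\in U$ in increasing order. For a non-degenerate box of values of $t$, the words $\ell_t(j)$ with $j\in V$ give the same list of columns as in \eqref{columns}. Since $\Theta=0$, the array $g(\ell_t)$ is null. By (O1), for every $t$,
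$$\E\,g\prod_{l\in U}\Psi_l(\bX(l))=\E\,g(\ell_t)\prod_{l\in U}\Psi_l(\bX(\ell_t(l))).$$
The word $\ell_t(l)$ does not depend on $t_l$, so the lemma follows from \eqref{null}.
\end{proof}

This proves Proposition \ref{extend}, and with it Theorem \ref{local}.

\section{A correspondence principle for the primes}

We next show how a dense subset of $\cP^d$ gives rise to a local law. From now on $N$ tends to infinity along a sequence. The data $\Sigma$, $\sim_1,\ldots,\sim_d$, $D$ and $\delta$ are fixed, and implied constants may depend on them. Everything else may depend on $N$. A quantity is \emph{negligible} if it is $O_C(\log^{-C}N)$ for every fixed $C$. Put
$$z:=\exp((\log\log N)^2),$$
so that $1/z$ is negligible. Let $z_0\leq z$ tend to infinity, let $W:=\prod_{p\leq z_0}p$, and let $Q\leq N^{1/2}$ be a positive integer all of whose prime factors divide $W$.

\begin{definition}[Random subspaces]\label{subspace}
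Let $\omega$ and $\xi\in\Z^d$ be random variables taking finitely many values. For $c\in[D]$ and $j\in\Sigma$, let $g_{c,j}:\Sigma\to\Z^d$ be a function determined by $\omega$. We require that $g_{c,j}(j)=0$, and that the $i^{\text{th}}$ coordinate $g_{c,j}(l)_i$ depends only on the $\sim_i$-class of $l$. The points
$$\xi_w:=\xi+\sum_{c\in[D]}\sum_{j\in\Sigma}g_{c,j}(w_c),\qquad w\in\Sigma^D,$$
form a \emph{random subspace}. It is \emph{good} if the following conditions hold, where $\omega'$ is an independent copy of $\omega$.
\begin{itemize}
\item[(S1)] All values of the $g_{c,j}$ lie in $W\Z^d$. For each $w$ we have $|\xi_w|\leq N/\log^2N$, and the coordinates of $\xi_w$ are coprime to $Q$.
\item[(S2)] For each $w$, let $\chi_\omega$ be the conditional density of $\xi_w\bmod Q$ given $\omega$, with respect to the uniform probability measure on $((\Z/Q\Z)^\times)^d$. Then $\E\langle\chi_\omega,\chi_{\omega'}\rangle^2\leq1+o(1)$.
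\item[(S3)] There is a $\sigma$-algebra $\cF$ such that $\xi$ is $\cF$-measurable, the $g_{c,j}$ are independent given $\cF$, and $\E\max_x\PP(g_{c,j}(l)_i=x\mid\cF)$ is negligible whenever $l\not\sim_ij$.
\item[(S4)] Let $i\in[d]$, and let $\Delta$ and $\Delta'$ be any two functions of $\omega$ of the form $(\xi_w-\xi_{w'})_i$. Then for every fixed $C>0$,
$$\E\prod_{\substack{p\leq z\\ \Delta(\omega)\equiv\Delta'(\omega')\not\equiv0\ (\mathrm{mod}\ p)}}\Big(1+\frac Cp\Big)=1+o(1).$$
\end{itemize}
\end{definition}

\begin{proposition}[Correspondence principle]\label{corr}
There is $D=D(|\Sigma|,d,\delta)$ with the following property. Suppose that we are given a good random subspace of dimension $D$ and $\delta$-dense sets $A\subset(\cP\cap[N])^d$. Then for infinitely many $N$ in the sequence there are $y\in\Z^d$, an outcome of $(\omega,\xi)$ and a variable word $\ell$ of length $D$ such that $Qy+\xi_{\ell(j)}\in A$ for all $j\in\Sigma$.
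\end{proposition}

To prove this, let $k:=|\Sigma|$, let $s$ be as in Theorem \ref{local}, and set
$$\kappa:=\frac1{10\cdot2^{sk}},\qquad R:=N^\kappa.$$
We take $D$ to be the dimension supplied by Theorem \ref{local} for the density $\kappa^d\delta$.

The primes up to $z$ will be sifted out exactly, as in the Cram\'er model used in \cite{tt}, and the larger ones by Selberg's sieve. Let $\rho$ be the indicator function of the integers with no prime factor $p\leq z$, and put $\Pi:=\prod_{p\leq z}(1-1/p)$. Selberg's weights $\lambda_e$ (see \cite[Chapter 7]{fi}) are supported on the squarefree $e\leq R$ with $\rho(e)=1$. They satisfy $\lambda_1=1$, $|\lambda_e|\leq1$ and
$$\sum_{e,e'}\frac{\lambda_e\lambda_{e'}}{[e,e']}=\frac1G,\qquad\text{where}\quad G:=\sum_{\substack{e\leq R\\ e\text{ squarefree}}}\frac{\rho(e)}{\varphi(e)}.$$
Moreover $\Pi\log R\leq G\ll\log N$. Define
$$\nu(x):=G\Big(\sum_{e\mid x}\lambda_e\Big)^2,$$
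so that $\nu(p)=G$ for all primes $p>R$. For a finite set $H\subset\Z$, let $\beta_p(H)$ be the proportion of $y\bmod p$ such that $p\nmid Qy+h$ for all $h\in H$. Put $\beta(H):=\prod_{p\leq z}\beta_p(H)$. Finally, let $\cI:=\{y\in\Z:N/\log N<Qy\leq N\}$.

\begin{lemma}[Sieve estimates]\label{sieve}
Let $y$ range over a subinterval of $\cI$ of length $\gg N/Q$. Let $H$ be a set of $O(1)$ integers. Let $h_1,\ldots,h_J$, with $0\leq J\leq2^{sk}$, be distinct integers coprime to $Q$ and of size at most $N/(2\log N)$. Then
\begin{equation}\label{correlation}
\E_y\prod_{h\in H}\rho(Qy+h)\prod_{a=1}^J\nu(Qy+h_a)-\beta(H)
\end{equation}
is negligible, uniformly in these data. Also, for fixed $C>0$,
\begin{equation}\label{moment}
\E_y\,\nu(Qy+h_a)^C\ll_C\log^{O_C(1)}N.
\end{equation}
\end{lemma}

\begin{proof}
Write $\nu(x)=\sum_{e\mid x}\gamma_e$. The coefficients are supported on squarefree $e\leq R^2$ with $\rho(e)=1$, and they satisfy $|\gamma_e|\leq G\tau_3(e)$ and $\sum_e\gamma_e/e=1$. The conditions $e_a\mid Qy+h_a$ for $a\in[J]$ are either inconsistent, or confine $y$ to one class modulo $e:=[e_1,\ldots,e_J]\leq N^{1/5}$. In the second case we apply the fundamental lemma of the sieve \cite[Chapter 6]{fi} within this class, with dimension $O(1)$ and level $N^{1/10}$. Its relative error is $O(\exp(-\log N/(10\log z)))$, and the class contains $\gg N^{3/10}$ values of $y$. So the mean of $\prod_{h\in H}\rho(Qy+h)$ on the class differs negligibly from $\beta(H)$.

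The sum of $\prod_a|\gamma_{e_a}|/e$ over all tuples is $\log^{O(1)}N$. It therefore suffices to show that the sum of $\prod_a\gamma_{e_a}/e$ over consistent tuples differs negligibly from $\sum\prod_a(\gamma_{e_a}/e_a)=1$. Pairwise coprime tuples contribute equally to both sums. The other tuples contribute $\ll\log^{O(1)}N\sum_{p>z}p^{-2}$ to the second sum. In the first sum, a prime dividing both $e_a$ and $e_{a'}$ must exceed $z$ and divide $h_a-h_{a'}$. There are $O(\log N)$ such primes, so these tuples contribute $\ll z^{-1}\log^{O(1)}N$. This proves the first claim.

The second follows from $\nu\leq G\tau^2$ and Shiu's bound \cite{shiu} for powers of the divisor function in a reduced residue class.
\end{proof}

Let $y$ be uniform in $\cI^d$ and independent of the random subspace. Put
$$x_w:=Qy+\xi_w,\qquad H_i:=\{\xi_{w,i}:w\in\Sigma^D\}.$$
By (S1), $\beta_p(H_i)$ equals $1$ for $p\mid Q$, and equals $1-1/p$ for the other $p\leq z_0$. For larger $p$ it is at least $1-k^D/p$. Hence $\beta(H_i)\gg(\log z)^{-O(1)}$. Define
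$$\cL:=\prod_{i=1}^d\frac1{\beta(H_i)}\prod_{h\in H_i}\rho(Qy_i+h),\qquad\nu_F:=\prod_{i=1}^d\ \prod_{w\in F/\sim_i}\nu(x_{w,i}),$$
where the last product has one factor for each $\sim_i$-class of $F$. Let $\mu_{F,N}$ be the law of $(1_A(x_w))_{w\in F}$ with respect to the weight $\cL\nu_F$. By Lemma \ref{sieve}, $\mu_{\emptyset,N}$ has mass $1+o(1)$. The next lemma is the counterpart of the compatibility proposition of \cite{tz}.

\begin{lemma}[Compatibility]\label{compat}
If $F$ is $([d],s)$-admissible and $F'\subset F$, then the marginal of $\mu_{F,N}$ on $\{0,1\}^{F'}$ is $\mu_{F',N}+o(1)$.
\end{lemma}

\begin{proof}
Fix a point of $\{0,1\}^{F'}$. We remove the factors of $\nu_F$ that are absent from $\nu_{F'}$ one at a time. Such a factor is $\nu(x_{w,i})$, where no word of $F'$ is $\sim_i$-equivalent to $w$. Let $C$ be the set of at most $s$ positions associated with $w$ and $i$, and put
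$$\cJ:=\{(c,j):c\in C,\ j\not\sim_iw_c\},\qquad|\cJ|\leq sk.$$
If $w'\in F$ and $w'\not\sim_iw$, then $(c,w'_c)\in\cJ$ for some $c$. Since $g_{c,j}(j)=0$, the point $x_{w'}$ does not depend on $g_{c,w'_c}$. So the error made in removing our factor has the form
$$\E\,\Phi\prod_{(c,j)\in\cJ}\Psi_{c,j},\qquad\Phi:=\cL\,\nu'\,(\nu(x_{w,i})-1).$$
Here $\nu'$ collects the remaining weights in the coordinates other than $i$. Each $\Psi_{c,j}$ is a product of indicator functions and weights in the coordinate $i$, and does not depend on $g_{c,j}$.

Condition on $y$, on $\cF$ and on the $g_{c,j}$ with $(c,j)\notin\cJ$, and apply \eqref{gcs}. Then remove the conditioning by H\"older's inequality and \eqref{moment}. We see that it is enough to show that
\begin{equation}\label{box}
\E\prod_{\epsilon\in\{0,1\}^\cJ}\Phi^\epsilon
\end{equation}
is negligible. Here each $g_{c,j}$ with $(c,j)\in\cJ$ has been replaced by two conditionally independent copies, and $\epsilon$ selects the copies. (If $\cJ$ is empty, the error is already of this form.)

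The average over $y$ in \eqref{box} splits into $d$ factors, each of size at most $\log^{O(1)}N$ by \eqref{moment}. Suppose that the $2^{|\cJ|}$ shifts $\xi^\epsilon_{w,i}$ are distinct. In the $i^{\text{th}}$ factor, expand the product of the terms $\nu-1$ and apply \eqref{correlation} with $H=\bigcup_\epsilon H_i^\epsilon$. The main terms cancel, so this factor is negligible. On the other hand, given all the other variables, an equality between two of the shifts prescribes the value of one copy of some $g_{c,j}(w_c)_i$ with $(c,j)\in\cJ$. By (S3) this has negligible probability.
\end{proof}

\begin{lemma}[Density]\label{density}
For each $w$, we have $\mu_{\{w\},N}(\{1\})\geq\kappa^d\delta-o(1)$.
\end{lemma}

\begin{proof}
Translate $y$ so that $x_w$ becomes $x:=Qy+\eta$, where $\eta\in[0,Q)^d$ is the residue of $\xi_w$. By (S1), the new range of each $y_i$ contains
$$\cI':=\{y:2N/\log N<Qy\leq N-N/\log N\}.$$
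The set $H_i$ becomes $\{\eta_i+(\xi_{w'}-\xi_w)_i:w'\in\Sigma^D\}$. The value of $\beta(H_i)$ is unchanged, and depends only on $\omega$. Put $\beta_0:=\beta(\{1\})=\Pi Q/\varphi(Q)$, and
$$\tilde\nu(x):=\prod_{i=1}^d\frac{\rho(x_i)\nu(x_i)}{\beta_0},\qquad\cM(x):=\E_\omega\,\chi_\omega(\eta)\prod_{i=1}^d\frac{\beta_0}{\beta(H_i)}\prod_{h\in H_i}\rho(Qy_i+h).$$
Discarding non-negative terms, we obtain
$$\mu_{\{w\},N}(\{1\})\geq(1-o(1))\,\E_x1_A\tilde\nu\cM,$$
where now $y$ is uniform in $(\cI')^d$ and $\eta$ is uniform among the tuples of reduced residues.

By Lemma \ref{sieve}, both $\E_x\tilde\nu$ and $\E_x\tilde\nu\cM$ are $1+o(1)$, and
$$\E_x\tilde\nu\cM^2=\E_{\omega,\omega'}\langle\chi_\omega,\chi_{\omega'}\rangle(\mathfrak S+o(1)),\qquad\mathfrak S:=\prod_{i=1}^d\frac{\beta_0\,\beta(H_i\cup H'_i)}{\beta(H_i)\beta(H'_i)}.$$
Here $H'_i$ is formed from $\omega'$ and the same $\eta$. In the $i^{\text{th}}$ factor of $\mathfrak S$, a prime $p\leq z_0$ contributes $1$. A prime $p>z_0$ contributes $1+n_p/p+O(p^{-2})$, where $n_p$ is the number of classes modulo $p$, other than that of $\eta_i$, which meet both $H_i$ and $H'_i$. So (S4) and H\"older's inequality give $\E\mathfrak S^2\leq1+o(1)$. By (S2) and Cauchy--Schwarz, $\E_x\tilde\nu\cM^2\leq1+o(1)$. Hence $\E_x\tilde\nu(\cM-1)^2=o(1)$, and therefore
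$$\E_x1_A\tilde\nu\cM=\E_x1_A\tilde\nu+o(1).$$

The variable $x$ ranges over $(1+o(1))(N\varphi(Q)/Q)^d$ points. By the prime number theorem, at least $(\delta-o(1))(N/\log N)^d$ of them lie in $A$. At each of these, $\tilde\nu=(G/\beta_0)^d\geq(\kappa\varphi(Q)\log N/Q)^d$. The lemma follows.
\end{proof}

Pass to a subsequence along which $\mu_{F,N}$ converges for every admissible $F$. By Lemmas \ref{compat} and \ref{density}, the limits form a $([d],s)$-local law with $\PP(X(w)=1)\geq\kappa^d\delta$ for all $w$. Theorem \ref{local} provides a line $F$ with $\mu_{F,N}(\{(1,\ldots,1)\})>0$ for all large $N$ in the subsequence. This proves Proposition \ref{corr}.

When verifying (S4) we shall use the following consequence of telescoping and Mertens' theorem. For any finite set $\mathcal S$ of primes,
\begin{equation}\label{tele}
\prod_{p\in\mathcal S}\Big(1+\frac Cp\Big)\leq1+O_C\Big(\sum_{p\in\mathcal S}\frac{\log^Cp}p\Big).
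\end{equation}

\section{Proof of Theorem \ref{main} and Proposition \ref{sharp}}

If Theorem \ref{main} is false for some $d,b,\delta$, then there is a sequence of counterexamples $(K,n,m,A)$ with $K\to\infty$. Put $N:=b^n$, $\Sigma:=\{0,\ldots,b-1\}^d$ and $k:=b^d$. Let $j\sim_il$ mean that $j_i=l_i$, and take $D$ from Proposition \ref{corr}. Let $z_0$ tend to infinity so slowly that $W\leq K^{1/10}$, and set
$$m_1:=\lfloor m/4\rfloor,\quad Q:=b^{2m_1},\quad t:=W\Big\lceil\frac{\log n}{\log m}\Big\rceil,\quad M:=\Big\lfloor\frac{m_1}{Dkt\varphi(W)}\Big\rfloor.$$
The lower bound on $m$ implies that $m\geq\log n$, and hence that $m\log^2m\geq K\log^2n$. So $t\leq2W\sqrt{m/K}$ and $M\gg\sqrt{mK}/W^2$. It follows that
\begin{equation}\label{sizes}
t/M=o(1),\qquad(k/M)^t\leq m^{-t/2}\leq n^{-W/2}.
\end{equation}
In particular $(k/M)^t$ is negligible.

Divide $\{0,\ldots,DktM-1\}$ into intervals of length $M$, and assign $t$ of them to each pair $(c,j)\in[D]\times\Sigma$. Independently and uniformly, choose one element $u$ from each interval, and one element $v$ of $[m_1]$. These choices constitute $\omega$. Let $\alpha_{c,j}\subset[2m_1-1]$ consist of the $t$ places $v+\varphi(W)u$ coming from the intervals assigned to $(c,j)$. Put
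$$r_{c,j}:=\sum_{e\in\alpha_{c,j}}b^e,\qquad g_{c,j}(l):=r_{c,j}\,(l-j).$$
Given $\omega$, we choose $\xi\in[0,Q)^d$ letter by letter, independently. At the places of $\alpha_{c,j}$ its letter is $j$. At place $0$ its letter is uniform among those whose entries are all coprime to $b$. Elsewhere its letter is uniform in $\Sigma$. Then $\xi_w$ is obtained from $\xi$ by writing $w_c$ at all the places of $\bigcup_j\alpha_{c,j}$, for each $c$. We check that this random subspace is good.

(S1) Let $p\leq z_0$. The $t$ summands of $r_{c,j}$ are congruent modulo $p$, and $p\mid t$. So $W\mid r_{c,j}$. The other requirements are clear.

(S2) Let $Y$ be the number of places chosen by both $\omega$ and $\omega'$. Then $\langle\chi_\omega,\chi_{\omega'}\rangle$ is either $0$ or $k^Y$. Given $\omega'$ and $v$, the variable $Y$ is a sum of independent indicators, with total mean at most $Dkt/M$. By \eqref{sizes},
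$$\E k^{2Y}\leq\exp(k^2Dkt/M)=1+o(1).$$

(S3) Let $\cF$ be generated by $\xi$ and $v$. Given $\cF$, the elements $u$ are independent. One that is assigned to $(c,j)$ is uniform among those elements of its interval whose place carries the letter $j$ in $\xi$. Given $v$, the numbers of such elements in the different intervals are independent, and each is distributed as $1+\operatorname{Bin}(M-1,1/k)$. The reciprocal of such a variable has mean at most $k/M$. If $l_i\neq j_i$ then $g_{c,j}(l)_i$ determines $\alpha_{c,j}$. So the expectation in (S3) is at most $(k/M)^t$.

(S4) We may assume that $\Delta=(\xi_w-\xi_{w'})_i$ with $w\not\sim_iw'$, as otherwise $\Delta=0$. By (S3), the event $\Delta(\omega)=\Delta'(\omega')$ has negligible probability. The product in (S4) is always at most $(\log z)^{O_C(1)}$, so we may ignore this event. Outside it we use \eqref{tele}. The non-zero integer $\Delta(\omega)-\Delta'(\omega')$ has $O(m)$ prime factors, so the primes $p>m^2$ contribute $o(1)$. The primes $p\leq z_0$ do not occur, by (S1).

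For the remaining primes, note that $\Delta$ is $b^v$ times an integer independent of $v$. It therefore lies in a given non-zero class modulo $p$ with probability at most $1/\operatorname{ord}_p(b)+1/m_1$. So it suffices to show that
$$\sum_{z_0<p\leq m^2}\frac{\log^Cp}p\Big(\frac1{\operatorname{ord}_p(b)}+\frac1{m_1}\Big)=o(1).$$
The terms with $1/m_1$ clearly sum to $o(1)$. The others form part of the tail of a convergent series, by an argument going back to Romanoff \cite{rom}. Indeed, a prime with $\operatorname{ord}_p(b)\leq X$ divides $\prod_{e\leq X}(b^e-1)$, so there are $O(X^2)$ such primes. Taking $X=P^{1/3}$, we see that the primes in $[P,2P]$ contribute $O(P^{-1/3}\log^CP)$.

Proposition \ref{corr} now gives points $Qy+\xi_{\ell(j)}\in A$ for $j\in\Sigma$. They form a combinatorial line whose wildcard set is a non-empty union of sets $\alpha_{c,j}$. This set lies in $[m-1]$, and has size at most
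$$Dkt\leq2DkW\frac{\log n}{\log m}\leq K\frac{\log n}{\log m}$$
once $K$ is large. This contradiction proves Theorem \ref{main}.

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $N=b^n$. By the upper bound sieve, for each $r\in[N]$ there are $O(N\log\log N/\log^2N)$ primes $p\leq N$ with $p+r$ prime. Let $\mathcal R\subset[N]$ have $O(\log^{1/2}N)$ elements. Delete from $(\cP\cap[N])^d$ every point whose first coordinate $p$ has $p+r$ prime for some $r\in\mathcal R$. This removes a proportion $o(1)$ of the points, and destroys every line with dilation in $\mathcal R$. There are at most $n^{1/2}$ non-empty sets $\alpha\subset\{0,\ldots,m-1\}$ with $|\alpha|\leq\frac12\log n/\log m$, so (i) follows.

For (ii), we also delete the points for which the number of zeros among the last $m$ digits of the first coordinate differs from $m/b$ by more than $C\sqrt m$. By Chebyshev's inequality and the Brun--Titchmarsh inequality modulo $b^m=N^{o(1)}$, this removes a proportion $O_b(C^{-2})$. So the remaining set is $\delta$-dense if $C$ is large. Any line in it has $|\alpha|\leq2C\sqrt m$. Since $\log m\leq2\log\log n$, this is at most $\frac12\log n/\log m$ when $c$ is small. But all such lines have already been destroyed.
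\end{proof}

\section{Proof of Theorem \ref{ip}}

We may assume that $k\geq2$. Suppose that there is a sequence of counterexamples with $L\to\infty$, so that $1/m$ is negligible. Let $\Sigma:=[k]$, take $D$ from Proposition \ref{corr}, and let $z_0$ tend to infinity so slowly that $W\leq\log\log N$.

We first simplify the generators. At least $m/2$ indices $u$ have $\max_j|h_{u,j}|\leq2kN/m$. By the pigeonhole principle, at least $m^{3/4}$ of these indices agree in the residues of all the $h_{u,j}$ modulo $W$, and in the signs (positive, zero or negative) of all the $(h_{u,j}-h_{u,l})_i$. Along a subsequence, this pattern of signs is fixed. Write $j\sim_il$ when the corresponding sign is zero.

Add up these generators in disjoint groups of $W$. The new generators, which we again call $h_{u,j}$, still form a counterexample to the conclusion. They have the same pattern of signs, lie in $W\Z^d$, and have size $O(WN/m)$. From them we form disjoint pools $\mathcal U_{c,j}$, for $c\in[D]$ and $j\in\Sigma$, each of size $M:=\lfloor m^{1/2}\rfloor$.

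Let $\theta\in[1/\log N,1/2]$ be a parameter, to be chosen below. Independently for each $(c,j)$, form $\alpha_{c,j}\subset\mathcal U_{c,j}$ by keeping each element independently with probability $\theta$, and then conditioning on the result being non-empty. Since $\theta M\to\infty$, the conditioning increases probabilities by a factor of at most $1+o(1)$. Let $\omega:=(\alpha_{c,j})$, and put
$$Q:=1,\qquad\xi:=0,\qquad g_{c,j}(l):=\sum_{u\in\alpha_{c,j}}(h_{u,l}-h_{u,j}).$$
Conditions (S1) and (S2) are immediate.

For the other two we use a standard bound of Littlewood--Offord type. Suppose that exactly $n\geq1$ of the integers $a_u$, $u\in\mathcal U_{c,j}$, are non-zero modulo a prime $p$. By Fourier inversion and H\"older's inequality,
\begin{equation}\label{lo}
\begin{split}
\max_x\PP\Big(\sum_{u\in\alpha_{c,j}}a_u\equiv x\ (\mathrm{mod}\ p)\Big)&\ll\frac1p\sum_{q\bmod p}\big|1-\theta+\theta e^{2\pi\sqrt{-1}\,q/p}\big|^n\\
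&\ll\frac1p+\frac1{\sqrt{\theta n}}.
\end{split}
\end{equation}
Letting $p\to\infty$, with $n=M$, gives (S3) for the trivial $\sigma$-algebra.

It remains to choose $\theta$ so that (S4) holds. Put $B:=\exp(\sqrt{\log\log N})$. With each prime $p\leq z$ we associate the $O(1)$ numbers
$$n=\big|\{u\in\mathcal U_{c,j}:p\nmid(h_{u,l}-h_{u,l'})_i\}\big|$$
obtained by varying $c,j,l,l',i$. Call $p$ \emph{bad} for $\theta$ if $1/B\leq\theta n\leq B$ for one of these numbers. Each prime is bad for only $O(1)$ of the values $\theta=B^{-3e}$, where $e$ is an integer with $1\leq e\leq\frac13\sqrt{\log\log N}$. So for one of these values,
$$\sum_{p\text{ bad}}\frac1p\ll\frac{\log\log z}{\sqrt{\log\log N}}=o(1).$$
Fix this $\theta$. The bad primes then change the product in (S4) by a factor $1+o(1)$.

Let $p$ be a prime which is not bad. A difference $\Delta=(\xi_w-\xi_{w'})_i$ is the sum over $(c,j)$ of the independent variables $\sum_{u\in\alpha_{c,j}}(h_{u,w_c}-h_{u,w'_c})_i$. If all of them have $\theta n<1/B$, then $p\mid\Delta$ with probability $1-O(1/B)$. Otherwise one of them has $\theta n>B$, and \eqref{lo} applies. In both cases, $\Delta$ lies in a given non-zero class modulo $p$ with probability $O(1/p+B^{-1/2})$. Now (S4) follows from \eqref{tele}, because
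$$\sum_{z_0<p\leq z}\frac{\log^Cp}p\Big(\frac1p+B^{-1/2}\Big)=o(1).$$

Proposition \ref{corr} gives points $y+\xi_{\ell(l)}\in A$ for $l\in[k]$. These have the form $a+\sum_{u\in\alpha}h_{u,l}$, where $\alpha$ is the union of the $\alpha_{c,j}$ over all $j$ and all wildcard positions $c$ of $\ell$. Since $\alpha$ is non-empty, we have a contradiction, and Theorem \ref{ip} is proved.

\section{Further remarks}\label{remarks}

The constant $K$ in Theorem \ref{main} must depend on $\delta$. For any $q$, the pigeonhole principle gives a $(1/q)$-dense set on which the number of zeros among the $n$ digits of the first coordinate is constant modulo $q$. Every line in this set has $|\alpha|$ divisible by $q$. Our proof gives no explicit value of $K$ or $L$, since Theorem \ref{local} was obtained by compactness. On the other hand, it makes no use of the Siegel--Walfisz theorem or of the inverse theorem for the Gowers norms.

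Theorem \ref{ip} is false with $m\leq\log^{1/2}N$. To see this, take $k=2$, $h_{u,1}=0$ and $h_{u,2}=(1,0,\ldots,0)$, and apply the deletion argument from the proof of Proposition \ref{sharp} with $\mathcal R=[m]$. So a power of $\log N$ is the correct order for the number of generators. We have not determined the best exponent $L$, nor shown that it can be taken independent of $\delta$. The optimal exponent is unknown even for $d=1$ and equal generators; see \cite{shao}.

For constellations with $h_{u,j}=r_uv_j$, the deletion argument only requires that the $r_u$ have many distinct subset sums. One may ask whether $\log^LN$ distinct subset sums always suffice, however few the generators are. We cannot prove this. The difficulty lies in condition (S4), which our construction need not satisfy when there are many small primes that each divide all but a few of the $r_u$.

\begin{thebibliography}{99}

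\bibitem{austin} T. Austin, \emph{Deducing the density Hales--Jewett theorem from an infinitary removal lemma}, J. Theoret. Probab. 24 (2011), 615--633.

\bibitem{cmt} B. Cook, \'A. Magyar, T. Titichetrakun, \emph{A multidimensional Szemer\'edi theorem in the primes via combinatorics}, Ann. Comb. 22 (2018), 711--768.

\bibitem{fz} J. Fox, Y. Zhao, \emph{A short proof of the multidimensional Szemer\'edi theorem in the primes}, Amer. J. Math. 137 (2015), 1139--1145.

\bibitem{fi} J. Friedlander, H. Iwaniec, \emph{Opera de Cribro}, Amer. Math. Soc., 2010.

\bibitem{fk78} H. Furstenberg, Y. Katznelson, \emph{An ergodic Szemer\'edi theorem for commuting transformations}, J. Analyse Math. 34 (1978), 275--291.

\bibitem{fk85} H. Furstenberg, Y. Katznelson, \emph{An ergodic Szemer\'edi theorem for IP-systems and combinatorial theory}, J. Analyse Math. 45 (1985), 117--168.

\bibitem{fk91} H. Furstenberg, Y. Katznelson, \emph{A density version of the Hales--Jewett theorem}, J. Analyse Math. 57 (1991), 64--119.

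\bibitem{gk} S. Goldman, M. Kearns, \emph{On the complexity of teaching}, J. Comput. System Sci. 50 (1995), 20--31.

\bibitem{gr} R. Graham, B. Rothschild, \emph{Ramsey's theorem for $n$-parameter sets}, Trans. Amer. Math. Soc. 159 (1971), 257--292.

\bibitem{gt} B. Green, T. Tao, \emph{The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. 167 (2008), 481--547.

\bibitem{linear} B. Green, T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010), 1753--1850.

\bibitem{hry} R. Han, Y. Rahimi, F. Yang, \emph{Primes with restricted-digit differences}, arXiv:2609.05810.

\bibitem{kal} O. Kallenberg, \emph{Probabilistic Symmetries and Invariance Principles}, Springer, 2005.

\bibitem{lmpp} A. Lott, \'A. Magyar, G. Petridis, J. Pintz, \emph{Polynomial configurations in dense subsets of the prime lattice}, arXiv:2504.14424.

\bibitem{polymath} D. H. J. Polymath, \emph{A new proof of the density Hales--Jewett theorem}, Ann. of Math. 175 (2012), 1283--1327.

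\bibitem{rom} N. P. Romanoff, \emph{\"Uber einige S\"atze der additiven Zahlentheorie}, Math. Ann. 109 (1934), 668--678.

\bibitem{shao} X. Shao, \emph{Narrower arithmetic progressions in the primes}, arXiv:2611.23488.

\bibitem{shiu} P. Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. 313 (1980), 161--170.

\bibitem{sz} E. Szemer\'edi, \emph{On sets of integers containing no $k$ elements in arithmetic progression}, Acta Arith. 27 (1975), 199--245.

\bibitem{tt} T. Tao, J. Ter\"av\"ainen, \emph{Quantitative bounds for Gowers uniformity of the M\"obius and von Mangoldt functions}, arXiv:2107.02158.

\bibitem{tz} T. Tao, T. Ziegler, \emph{A multi-dimensional Szemer\'edi theorem for the primes via a correspondence principle}, Israel J. Math. 207 (2015), 203--228; arXiv:1306.2886.

\bibitem{narrow} T. Tao, T. Ziegler, \emph{Narrow progressions in the primes}, in: Analytic Number Theory, Springer, 2015, 357--379.

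\bibitem{rd} \emph{Arithmetic progressions in primes with restricted digits}, preprint, arXiv:2612.23688.

\end{thebibliography}

\end{document}
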